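\documentclass[letterpaper,abstract=true]{scrartcl}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}{Hypothesis}
\renewcommand{\thehyp}{\Alph{hyp}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\Pc}{\mathcal P}
\newcommand{\M}{\mathfrak M}
\newcommand{\Bf}{\mathfrak B}
\newcommand{\fh}{\mathfrak h}
\newcommand{\po}{\mathsf p}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
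\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}
\title{Return to Equilibrium for Interacting Continuum Fermions in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an infinite gas of non-relativistic fermions in $\R^2$ with a stable, analytic and exponentially decaying pair potential. There is no ultraviolet cutoff, and the coupling strength, the chemical potential and the positive temperature are arbitrary. We prove that the equilibrium dynamics is ergodic: every conserved observable is central, and the Liouvillean has no nonzero eigenvalue. Consequently, the gas returns to equilibrium in the time mean after every local perturbation. The proof combines local Galilei boosts with a light cone of radius $t\log t$, which we establish first.
\end{abstract}

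\section{Introduction}

An infinite quantum system in thermal equilibrium is described by an algebra of observables, a time evolution $(\tau_t)_{t\in\R}$ and a KMS state $\omega$. Such a system is expected to act as its own heat bath. If it is disturbed by a local unitary $u$, the disturbance should fade away, at least in the time mean:
\begin{equation}\label{eq:rte}
\lim_{T\to\infty}\frac1T\int_0^T\bigl|\omega(u^*\tau_t(A)u)-\omega(A)\bigr|\dd t=0
\qquad\text{for all observables }A.
\end{equation}
This property is called return to equilibrium \cite{Rob,BR}. It fails in finite volume, where the motion is almost periodic, and it is one of the main reasons for constructing an infinite-volume dynamics.

For the ideal Fermi gas, \eqref{eq:rte} follows from the Riemann--Lebesgue lemma. It persists for an ideal gas with a weak interaction confined to a bounded region \cite{BM}, and for small systems coupled to ideal reservoirs \cite{JP,BFS}. These proofs rely on the dynamics being free at spatial infinity, which is not the case for a gas with a pair interaction.

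For such a gas even the dynamics is problematic, see \cite[Section~6.3]{BR}. Siebert \cite{Sie26} recently proved that it is not pointwise-norm continuous and does not preserve the CAR algebra. It does act on a larger algebra \cite{Sie24}, for which the KMS property of limits of Gibbs states was left open. A dynamics on the CAR algebra is obtained if the interaction has an ultraviolet cutoff \cite{NT91,GNRS,HLS}. Without a cutoff, Lemm, Lu and Singh \cite{LLS} proved a Lieb--Robinson bound in one dimension. It applies to a large class of states, also out of equilibrium, and its light cone grows exponentially in time.

The idea that Galilei invariance should force good ergodic behavior is due to Narnhofer and Thirring \cite{NT89,NT91}. A boost adds a spatial translation to the time evolution, so clustering in space ought to imply clustering in time. They derived mixing properties of this kind for interactions with a cutoff in the relative velocity. For these models, Narnhofer \cite{Nar08,Nar20} studied weak asymptotic abelianness in the tracial state and in invariant states with clustering assumptions. A relativistic version, which yields suitable invariant states near a given one, is in \cite{JNW}. A basic obstacle is that a boost maps a thermal state to a disjoint one, so that it is hard to say anything about one given state in its own rest frame. Similarly, for lattice systems Ampelogiannis and Doyon \cite{AD} proved ergodicity along space-time rays of almost every velocity, which leaves out velocity zero.

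Here we prove \eqref{eq:rte} for fermions in $\R^2$ with the Hamiltonian
\[
\sum_j(-\Delta_j-\mu)+\sum_{i<j}W(x_i-x_j),
\]
where $W$ is stable, analytic and exponentially decaying, for example a repulsive Gaussian. The result holds for every thermodynamic limit of periodic Gibbs states, at every positive temperature. It needs no smallness, sign or clustering assumption. We know of no earlier proof of return to equilibrium for a non-relativistic quantum gas with a pair potential in the plane.

We first show that, in a Gibbs state, a local observable spreads by at most $Ct\log t$ in time $t$. This also constructs the dynamics on the von Neumann algebra of the state. As in work on lattice bosons \cite{KVS,DLL} and in \cite{LLS}, we compare with a truncated dynamics. Our truncation has a velocity which is only linear in the cutoffs on momentum and particle number. We then run a virial argument with boosts confined to a large region, using the logarithmic cutoff known from the absence of crystalline order in two dimensions \cite{Mer,FP}. This argument tolerates the factor $\log t$ in the light cone, but no higher power of it.

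The model and the results are stated in Section~\ref{sec:setup}. All proofs are in Section~\ref{sec:proofs}, which starts with a sketch. The main result, Theorem~\ref{thm:main}, is proved in Section~\ref{sec:main}.

\section{Setup and Main Results}\label{sec:setup}

\subsection{Fock space and local observables}

Let $\fh$ be $L^2(\R^2)$ or $L^2(\T_\ell)$, where $\T_\ell=(\R/\ell\Z)^2$ and $\ell\in\mathbb N$. Let $\F$ be the fermionic Fock space over $\fh$, with annihilation and creation operators $a(f)$ and $a^*(f)$ of norm $\norm f$. We write $\po=-i\nabla$, $\ip q=(1+|q|^2)^{1/2}$, and $\dG$ for second quantization. For a function $u$ we set $n(u)=\dG(u)=\sum_ju(x_j)$. The number operators are $N=n(1)$ and $N_\Lambda=n(\one_\Lambda)$.

Let $\Pc$ be the unital $*$-algebra generated by the $a(f)$ with $f\in C_c^\infty(\R^2)$. Its norm closure is the CAR algebra $\mathfrak A$. For $R\in\mathbb N$ let $\Lambda_R=[-R,R)^2$, and let $\Bf_R$ be the von Neumann algebra generated by the $a(f)$ with $f\in L^2(\Lambda_R)$. It is isomorphic to the algebra of all bounded operators on the Fock space over $L^2(\Lambda_R)$. We identify $\T_\ell$ with $[-\ell/2,\ell/2)^2$. Then each element of $\Pc$ or $\Bf_R$ acts on the Fock space of every sufficiently large torus.

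\subsection{The Hamiltonian and its Gibbs states}

The pair potential $W\colon\R^2\to\R$ is even and satisfies the following two hypotheses.

\begin{hyp}[Analyticity and decay]\label{hyp:A}
There are $0<m\le1$ and $C_W>0$ such that $W$ extends holomorphically to $\{z\in\mathbb C^2:|\operatorname{Im}z|<2m\}$, with $|W(z)|\le C_We^{-2m|\operatorname{Re}z|}$.
\end{hyp}

\begin{hyp}[Stability]\label{hyp:B}
For all $n$ and all $x_1,\dots,x_n\in\R^2$, one has $\sum_{i<j}W(x_i-x_j)\ge-C_Wn$.
\end{hyp}

\begin{ex}
For every $\lambda>0$, both hypotheses hold for $\lambda e^{-|x|^2}$ and for the softened Yukawa potential $\lambda e^{-\ip x}/\ip x$. They hold for $\lambda(2e^{-2|x|^2}-e^{-|x|^2})$, which has an attractive tail and is stable because it is positive definite. They also hold for the convolution of a Gaussian with any bounded, even, compactly supported stable potential. In that case stability follows by averaging over independent Gaussian displacements of the particles.
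\end{ex}

Fix $\beta>0$ and $\mu\in\R$. On the Fock space over $L^2(\T_\ell)$ we define
\[
H_\ell=\dG(\po^2-\mu)+\sum_{i<j}W_\ell(x_i-x_j),\qquad W_\ell(x)=\sum_{k\in\Z^2}W(x+\ell k).
\]
Applying Hypothesis~\ref{hyp:B} to many periodic copies of a configuration shows that $W_\ell$ is stable uniformly in $\ell$. Hence $e^{-\beta H_\ell}$ is trace class, for every choice of $\beta$ and $\mu$. We set
\[
\omega_\ell(A)=\frac{\operatorname{tr}(e^{-\beta H_\ell}A)}{\operatorname{tr}e^{-\beta H_\ell}},
\qquad \tau^\ell_t(A)=e^{itH_\ell}Ae^{-itH_\ell}.
\]
A \emph{limit Gibbs state} is a state $\omega$ on $\mathfrak A$ such that $\omega_\ell\to\omega$ pointwise on $\Pc$ along some sequence $\ell\to\infty$. Such states exist by a diagonal argument, and they are translation invariant. Once $\omega$ is fixed, all limits in $\ell$ are taken along its sequence. We denote its GNS representation by $(\mathcal H_\omega,\pi_\omega,\Omega_\omega)$, set $\M=\pi_\omega(\mathfrak A)''$, and omit $\pi_\omega$ from the notation.

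\subsection{Main results}

In all statements below we assume Hypotheses~\ref{hyp:A} and~\ref{hyp:B}, and $\omega$ is any limit Gibbs state. The first theorem provides the dynamics.

\begin{thm}[Dynamics and light cone]\label{thm:dyn}
The representation $\pi_\omega$ extends normally to each $\Bf_R$, and $\Omega_\omega$ is separating for $\M$. There is a self-adjoint operator $L_\omega$ with $L_\omega\Omega_\omega=0$ such that $\tau^\omega_t(A)=e^{itL_\omega}Ae^{-itL_\omega}$ defines automorphisms of $\M$, the state $\omega$ is $(\tau^\omega,\beta)$-KMS, and
\begin{equation}\label{eq:green}
\lim_{\ell\to\infty}\omega_\ell\bigl(\tau^\ell_{t_1}(B_1)\cdots\tau^\ell_{t_k}(B_k)\bigr)
=\omega\bigl(\tau^\omega_{t_1}(B_1)\cdots\tau^\omega_{t_k}(B_k)\bigr)
\end{equation}
for all $B_j\in\Pc$ and $t_j\in\R$. Moreover, there is $c_0>0$ such that for each $B\in\Pc$ there are $B_{R,t}\in\Bf_R$ with $\norm{B_{R,t}}\le\norm B$ and
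\begin{equation}\label{eq:cone}
\sup_{|t|\le c_0R/\log R}\norm{(\tau^\omega_t(B)-B_{R,t})\Omega_\omega}=o(1/\log R),\qquad R\to\infty.
\end{equation}
\end{thm}

The center $\M\cap\M'$ consists of the macroscopic observables which distinguish the phases present in $\omega$. Our main result says that no other observable is conserved.

\begin{thm}[Ergodicity]\label{thm:main}
One has
\[
\{Q\in\M:\tau^\omega_t(Q)=Q\text{ for all }t\in\R\}=\M\cap\M',
\]
and $L_\omega$ has no eigenvalue other than $0$. If $\omega$ is a factor state, this eigenvalue is simple.
\end{thm}

\begin{cor}[Return to equilibrium]\label{cor:rte}
Let $\varphi$ be a normal state on $\M$ which agrees with $\omega$ on the center. Then
\[
\lim_{T\to\infty}\frac1T\int_0^T\bigl|\varphi(\tau^\omega_t(A))-\omega(A)\bigr|\dd t=0
\qquad\text{for all }A\in\M.
\]
In particular, \eqref{eq:rte} holds for every unitary $u\in\M$. If $\omega$ is a factor state, the conclusion holds for every normal state $\varphi$.
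\end{cor}

\begin{rem}
Equivalently, $\varphi(\tau_t^\omega(A))\to\omega(A)$ as $t\to\infty$ outside a set of density zero. We do not show that this set can be omitted, and we obtain no rate. Analyticity, as opposed to smoothness, is used only for the momentum bound in Lemma~\ref{lem:momentum}. The proof of Theorem~\ref{thm:main} does not extend to three dimensions.
\end{rem}

\section{Proofs}\label{sec:proofs}

A conserved observable that is not translation invariant describes a pattern frozen into the gas. Give all particles in a region of radius $R$ a velocity of order $1/R$. In two dimensions this costs a bounded amount of energy, which can be made small. By the light cone, the origin cannot distinguish this operation from a global boost up to time $R/\log R$. The pattern at the origin therefore moves by a distance of order $1/\log R$.

We show that this is compatible with conservation only if some local observable has spectral weight of order $1/\log R$ at frequencies within logarithmic factors of $1/R$. For $R_j=(j!)^4$ these frequency windows are disjoint. Since $\sum_j1/\log R_j=\infty$ and the total weight is finite, there is no frozen pattern.

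We work on $\T_\ell$ and drop the index $\ell$ from $H_\ell$ and $\tau^\ell_t$. Infinite-volume objects keep the index $\omega$. The constants $C,c>0$ depend only on $W$, $\beta$, $\mu$, and on the objects shown in a subscript. On the torus, $|x|$ is the distance from $x$ to $0$. By Hypothesis~\ref{hyp:A} and Cauchy's estimates,
\begin{equation}\label{eq:W}
|W_\ell(x+iy)|\le Ce^{-m|x|}\quad(|y|\le m),\qquad |\partial^\alpha W_\ell(x)|\le C_\alpha e^{-m|x|}.
\end{equation}
For an integer point $x$, we write $\one_x$ for the indicator function of the cell $x+[0,1)^2$, and $N_x=n(\one_x)$. Sums over $x$ and $y$ run over such points.

Let $\Omega$ be the square root of the density matrix of $\omega_\ell$, regarded as a unit vector in the space of Hilbert--Schmidt operators. On this space let $L\xi=H\xi-\xi H$, so that $e^{itL}B\Omega=\tau_t(B)\Omega$. In an eigenbasis of $H$ one checks that
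\begin{equation}\label{eq:kms}
e^{-\beta L/2}X\Omega=\Omega X,
\end{equation}
and that for bounded $B$ and $k\in L^1(\R)$,
\begin{equation}\label{eq:right}
u(L)B\Omega=\Omega\int k(t)\tau_t(B)\dd t\qquad\text{if }\ e^{\beta E/2}u(E)=\int k(t)e^{itE}\dd t .
\end{equation}
All eigenfunctions of $H$ with a fixed particle number are smooth. The calculations with unbounded operators below are made on them.

\subsection{Particle number and momentum in the Gibbs state}

The first lemma uses a linearized form of the energy--entropy inequality \cite[Theorem~5.3.15]{BR}.

\begin{lem}[Local particle number]\label{lem:number}
There are $\nu\in(0,m/4]$ and $s>0$, independent of $\ell$, such that $w(x)=e^{-\nu|x|}$ satisfies $\norm{e^{sn(w)}\Omega}\le C$. In particular, $\omega_\ell(e^{cN_x})\le C$ for every cell.
\end{lem}

\begin{proof}
For $0\le s\le1$ put $F=e^{sn(w)}$ and $\ip X_s=\omega_\ell(FXF)/\omega_\ell(F^2)$. We have
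\begin{equation}\label{eq:pull}
Fa(f)=a(e^{-sw}f)F,\qquad Fa^*(f)=a^*(e^{sw}f)F.
\end{equation}
The inequality $-\beta E\le t+e^{-t-\beta E}$ and \eqref{eq:kms} give
\begin{equation}\label{eq:eeb}
-\beta\ip{X\Omega,LX\Omega}\le t\norm{X\Omega}^2+e^{-t}\norm{X^*\Omega}^2,\qquad t\in\R.
\end{equation}
Let $\chi$ be real and smooth, supported in $\{|x|<1/4\}$, with $\int\chi^2=1$. We apply \eqref{eq:eeb} to $X=a(e^{iq\cdot}\chi(\cdot-y))F$ with $t=\beta|q|^2/2$, and integrate over $q\in\R^2$ with the measure $(2\pi)^{-2}\dd q$.

Let $H\psi=E\psi$, and write $\chi_j=\chi(x_j-y)$ and $\Phi_j=\sum_{i\ne j}W_\ell(x_i-x_j)$. The Hamiltonian without particle $j$ is $H-(\po_j^2-\mu+\Phi_j)$. Also, $\ip{u\psi,(H-E)u\psi}=\norm{|\nabla u|\psi}^2$ for real Lipschitz functions $u$ of the configuration. Plancherel's theorem therefore gives
\[
-\int\ip{X\psi,(H-E)X\psi}\frac{\dd q}{(2\pi)^2}
=\sum_j\Bigl(\norm{\po_j\chi_jF\psi}^2+\ip{F\psi,\chi_j^2(\Phi_j-\mu)F\psi}-\norm{|\nabla(\chi_jF)|\psi}^2\Bigr).
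\]
After division by $\beta$, the first term on the right of \eqref{eq:eeb} contributes $\frac12\sum_j\norm{\po_j\chi_jF\psi}^2$. By \eqref{eq:pull}, the second contributes at most $C\norm{F\psi}^2$. We insert
\[
|\nabla(\chi_jF)|^2\le2F^2\bigl(|\nabla\chi_j|^2+s^2\chi_j^2n(w)\bigr),\qquad
\norm{\po_j\chi_j\Psi}^2\ge\tfrac12\norm{\chi_j\po_j\Psi}^2-\norm{|\nabla\chi_j|\Psi}^2,
\]
and integrate over $y\in\T_\ell$ with the weight $w(y)$. With $\tilde w=w*\chi^2$ this yields
\begin{equation}\label{eq:balance}
\Bigl\langle\tfrac14\dG(\po\cdot\tilde w\po)+\sum_j\tilde w(x_j)\Phi_j\Bigr\rangle_s
\le C_\nu+C\ip{n(w)+s^2n(w)^2}_s .
\end{equation}
Note that $w/2\le\tilde w\le2w$ and $\tilde w(x)\le e^{\nu|x-x'|}\tilde w(x')$.

Let $S=\sum_xw(x)N_x^2$. The $j$-th Neumann eigenvalue of the unit square is at least $c(j-1)$, so $k$ fermions in a cell have kinetic energy at least $ck(k-1)/2$ there. Hence
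\[
\tfrac14\dG(\po\cdot\tilde w\po)\ge c_1S-Cn(w),
\]
with $c_1>0$ independent of $\nu$. In the interaction term $\sum_{i\neq j}\tilde w(x_j)W_\ell(x_i-x_j)$, replace $\tilde w(x_j)$ by $\min\{\tilde w(x_i),\tilde w(x_j)\}$. The resulting sum is at least $-Cn(w)$, by stability applied to the particles in $\{\tilde w>r\}$ and integration over $r>0$. By \eqref{eq:W}, the error of the replacement is at most
\[
C\nu\sum_{x,y}\min\{w(x),w(y)\}e^{-m|x-y|/2}N_xN_y\le C\nu S.
\]
Fix $\nu$ so small that $C\nu\le c_1/2$. Since $n(w)^2\le CS$ by Cauchy--Schwarz, \eqref{eq:balance} becomes
\[
\ip{n(w)^2}_s\le C+C\ip{n(w)}_s+Cs^2\ip{n(w)^2}_s .
\]
Thus $\frac{\mathrm d}{\mathrm ds}\log\omega_\ell(F^2)=2\ip{n(w)}_s\le C$ for all small $s$. Integration proves the first claim, and translation invariance gives the second.
\end{proof}

We keep $w$ and $s$ fixed from now on. For $p\in(2\pi/\ell)\Z^2$, let $\varrho(p)$ be the mean occupation number of the plane wave with momentum $p$. For a Schwartz function $f$ on $\R^2$, let $a(f)$ be the annihilation operator of its periodization. With $\hat f(p)=\int f(x)e^{-ip\cdot x}\dd x$, translation invariance gives
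\begin{equation}\label{eq:occ}
\norm{a(f)\Omega}^2=\ell^{-2}\sum_p\varrho(p)|\hat f(p)|^2 .
\end{equation}

\begin{lem}[Momentum distribution]\label{lem:momentum}
One has $\ell^{-2}\sum_pe^{c|p|}\varrho(p)\le C$.
\end{lem}

\begin{proof}
With $\Phi(x)=n(W_\ell(x-\cdot))$, the equation of motion is
\begin{equation}\label{eq:eom}
[H,a(f)]=-a\bigl((\po^2-\mu+\Phi)f\bigr),
\end{equation}
where $\Phi$ refers to the particles that remain after the annihilation. We expand in the coherent states $f_{y,q}(x)=\pi^{-1/2}e^{iq\cdot x-|x-y|^2/2}$:
\begin{equation}\label{eq:coh}
a(u)=(2\pi)^{-2}\iint\ip{u,f_{y,q}}\,a(f_{y,q})\dd y\dd q .
\end{equation}
If $u$ contains $\Phi$, the coefficients are multiplication operators. The function $G(q)=\norm{a(f_{y,q})\Omega}$ is bounded by $C$ and does not depend on $y$.

Let $|p|\ge1$. By \eqref{eq:eom}, $(L+|p|^2)a(f_{0,p})\Omega=-a(u)\Omega$, where
\[
u(x)=\bigl(2ip\cdot x+2-|x|^2-\mu+\Phi(x)\bigr)f_{0,p}(x).
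\]
In the integral $\ip{u,f_{y,q}}$ we shift the contour by $m$ in the imaginary direction of $q-p$. On the shifted contour $|\Phi|\le Ce^{\nu|x|}n(w)$ by \eqref{eq:W}. Hence
\[
|\ip{u,f_{y,q}}|\le Ce^{-m|p-q|}e^{-|y|^2/8}\bigl(|p|+n(w)\bigr).
\]
Further, $n(w)\le|p|+Ce^{-s|p|/2}e^{sn(w)}$, and $\norm{e^{sn(w)}a(f_{y,q})\Omega}\le C$ by \eqref{eq:pull} and Lemma~\ref{lem:number}. Therefore
\[
\norm{(L+|p|^2)a(f_{0,p})\Omega}\le Ce^{-s|p|/2}+C|p|\int e^{-m|p-q|}G(q)\dd q .
\]
By \eqref{eq:kms}, the component of $a(f_{0,p})\Omega$ with $L\le-|p|^2/2$ has norm at most $Ce^{-\beta|p|^2/4}$. On the remaining component $L+|p|^2\ge|p|^2/2$. So, for some $0<c\le m/2$,
\[
G(p)\le Ce^{-c|p|}+\frac C{|p|}\int e^{-m|p-q|}G(q)\dd q .
\]
Let $S_M=\sup_p\min\{e^{c|p|},M\}G(p)$, which is finite. We use the last inequality outside a large fixed ball and $G\le C$ inside it. This gives $S_M\le C+S_M/2$ for every $M\geq1$, and thus $G(p)\le Ce^{-c|p|}$. To conclude, express $G(p)^2$ by \eqref{eq:occ} and integrate against $e^{c|p|}$.
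\end{proof}

The next lemma transfers estimates from $\Omega$ to the vectors $B\Omega$.

\begin{lem}[Local excitations]\label{lem:transfer}
For $B\in\Pc$ one has $\norm{LB\Omega}\le C_B$. For all bounded operators $B,D$ and all $E\ge1$,
\begin{equation}\label{eq:transfer}
\norm{DB\Omega}\le Ce^{2\beta E}\norm B\norm{D\Omega}+\norm D\,\norm{\one(|L|\ge E)B\Omega}.
\end{equation}
\end{lem}

\begin{proof}
For $f\in C_c^\infty$, integration by parts and \eqref{eq:W} give $|\ip{\Phi f,f_{y,q}}|\le C_f\ip q^{-3}e^{-|y|}n(w)$. By \eqref{eq:pull}, \eqref{eq:eom} and \eqref{eq:coh}, the operator $[H,B]e^{-sn(w)}$ is then bounded uniformly in $\ell$ for $B=a(f)$ and $B=a^*(f)$. The Leibniz rule and \eqref{eq:pull} extend this to all $B\in\Pc$. Lemma~\ref{lem:number} now gives the first claim.

Let $u\in C_c^\infty((-2,2);[0,1])$ be equal to $1$ on $[-1,1]$. The function $r\mapsto e^{\beta Er/2}u(r)$ has $H^1$-norm at most $Ce^{2\beta E}$, which bounds the $L^1$-norm of its Fourier transform. By \eqref{eq:right} and scaling, $u(L/E)B\Omega=\Omega Y$ with $\norm Y\le Ce^{2\beta E}\norm B$. Now apply $D$ to $B\Omega=\Omega Y+(1-u(L/E))B\Omega$.
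\end{proof}

\subsection{A truncated dynamics with linear velocity}

We cut off momenta and cell occupations at a common level $K\ge1$. Throughout, $\ell\ge20R$.

Fix a real $\epsilon_0\in C_c^\infty(\R^2)$ with $\epsilon_0(q)=|q|^2$ for $|q|\le2$. With a standard Gaussian vector $\zeta$ in $\R^2$, set
\[
\epsilon(q)=\mathbb E\bigl[K^2\epsilon_0((q+\zeta)/K)\bigr]-2 .
\]
Since $\mathbb E|q+\zeta|^2=|q|^2+2$, we have
\begin{equation}\label{eq:eps}
\bigl||q|^2-\epsilon(q)\bigr|\le
\begin{cases}Ce^{-K},&|q|\le K,\\ C|q|^2,&|q|>K.\end{cases}
\end{equation}
On $L^2(\R^2)$, the operator $\epsilon(\po)+2$ is convolution with $J(x)=K^4\check\epsilon_0(Kx)e^{-|x|^2/2}$, and
\begin{equation}\label{eq:kernel}
\int|J(x)|e^{m|x|}\dd x\le CK^2,\qquad\int|J(x)|(e^{m|x|}-1)\dd x\le CK .
\end{equation}
Next, fix $\theta\in C_c^\infty((-1,2);[0,1])$ with $\theta=1$ on $[0,1]$, and let $\theta_x=\theta(N_x/K)$. For cells $x,y$ in $\Lambda_{3R}$ put
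\[
U_{xy}=\theta_x\theta_y\sum_{i,j}\one_x(x_i)\one_y(x_j)W(x_i-x_j),
\]
where the terms $i=j$ are included. The truncated Hamiltonian is
\[
H_R=\dG(h_R)+\frac12\sum_{x,y\in\Lambda_R}U_{xy},\qquad
h_R=\one_{\Lambda_R}\bigl(\epsilon(\po)-\mu-\tfrac12W(0)\bigr)\one_{\Lambda_R}.
\]
For $B\in\Pc\cap\Bf_R$ we define $B_{R,t}=e^{itH_R}Be^{-itH_R}$. This element of $\Bf_R$ does not depend on $\ell$.

The terms $U_{xy}$ have norm of order $K^2$, so the usual Lieb--Robinson argument would give a velocity of at least that order. To gain a factor $K$, we track only commutators with the field operator. A related restriction to one-particle observables was used for mean-field dynamics in \cite{ES}.

Let $\ba$ be the map from $\F$ to $\fh\otimes\F$ given by
\[
(\ba\psi)(z;x_1,\dots,x_n)=\sqrt{n+1}\,\psi(z,x_1,\dots,x_n).
\]
One-particle operators act on the factor $\fh$. We set
\[
\ba_x=\one_x\ba,\qquad \bb_x=\ba_x\,\theta\bigl(N_x/(3K)\bigr),
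\]
so that $\ba_x^*o\,\ba_y=\dG(\one_xo\one_y)$ for a one-particle operator $o$. Call a bounded operator $B$ on $\F$ \emph{homogeneous} if it changes the particle number by a fixed integer $k$, and let it act on $\fh\otimes\F$ as $(-1)^k\,1\otimes B$. Then $[X,B]=XB-BX$ is defined for operators $X$ between any two of the spaces $\F$ and $\fh\otimes\F$, and it obeys the Leibniz rule in $X$. Such identities are read on vectors with finitely many particles. Define
\[
c_x(B)=\max\bigl\{\norm{[\ba_x,B]},\norm{[\ba_x,B^*]}\bigr\}.
\]
For a monomial $B\in\Pc$, the CAR show that $c_x(B)\le C_B$, and that $c_x(B)=0$ for cells away from the supports of its test functions.

\begin{lem}[Linear velocity]\label{lem:lr}
For homogeneous $B$,
\begin{equation}\label{eq:lip}
\norm{[\bb_x,B]}+\norm{[\bb_x^*,B]}\le Cc_x(B),\qquad
\norm{[U_{xy},B]}\le CK^{3/2}e^{-m|x-y|}\bigl(c_x(B)+c_y(B)\bigr).
\end{equation}
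For every monomial $B\in\Pc\cap\Bf_R$,
\begin{equation}\label{eq:lr}
c_x(B_{R,t})\le C_B\,e^{CK|t|-m|x|/2}.
\end{equation}
\end{lem}

\begin{proof}
We say that $X$ has \emph{order $r$} on a set $I$ of cells if, for all homogeneous $B$,
\[
\norm X\le CK^r,\qquad\norm{[X,B]}\le CK^{r-1/2}\sum_{x\in I}c_x(B).
\]
By the Leibniz rule, orders add under products.

On $\F\oplus(\fh\otimes\F)$ consider the self-adjoint operator
\[
D=\begin{pmatrix}0&\ba_x^*\\ \ba_x&0\end{pmatrix}.
\]
It preserves the total number of particles and is bounded in each sector. Since $\norm{[D,B]}=c_x(B)$, we have $\norm{[e^{itD},B]}\le|t|c_x(B)$. By Fourier inversion, $u(D/\sqrt K)$ has order $0$ on $\{x\}$, uniformly for $u$ in bounded subsets of $C_c^\infty(\R)$. The upper left entry of $u(D^2/K)$ is $u(N_x/K)$, and the lower left entry of $Du(D^2/K)$ is $\ba_xu(N_x/K)$. Hence $u(N_x/K)$ has order $0$, while $\bb_x$ and $\bb_x^*$ have order $1/2$.

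Let $e_q(z)=e^{iq\cdot z}$. The operator
\[
\sigma_{x,q}=\theta_x\,n(e_q\one_x)=\theta_x\,\bb_x^*e_q\bb_x
\]
has order $1$, uniformly in $q$. With $\theta_x^+=\theta((N_x+1)/K)$, direct calculation gives
\[
[\ba_x,\sigma_{x,q}]=\bigl(\theta_x^+e_q+(\theta_x^+-\theta_x)\,n(e_q\one_x)\bigr)\ba_x .
\]
The bracket vanishes when $N_x\ge2K$. We may therefore replace $n(e_q\one_x)$ by $\bb_x^*e_q\bb_x$ and $\ba_x$ by $\bb_x$. Since $\theta^+_x-\theta_x$ has order $-1$, the commutator has order $1/2$. Also $[\ba_x,\sigma_{y,q}]=0$ for $y\ne x$.

Multiply $W$ by a smooth cutoff equal to $1$ on $x-y+[-1,1]^2$ and take the Fourier transform. This gives
\[
U_{xy}=\int v_{xy}(q)\,\sigma_{x,q}\sigma_{y,-q}\dd q,\qquad\int|v_{xy}(q)|\dd q\le Ce^{-m|x-y|}.
\]
So $e^{m|x-y|}U_{xy}$ has order $2$ on $\{x,y\}$, which completes the proof of \eqref{eq:lip}. Likewise, $e^{m|x-y|}[\ba_x,U_{xy}]$ has order $3/2$. It follows that $[\ba,H_R]=h_R\ba+Y$, where $Y$ is bounded and
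\begin{equation}\label{eq:source}
\norm{[\one_xY,B]}\le CK\sum_ye^{-m|x-y|}c_y(B).
\end{equation}

Write $B_t=B_{R,t}$ and $X(t)=[\ba,B_t]$. By the Jacobi identity,
\[
X'(t)=i(h_R+H_R)X(t)-iX(t)H_R+i[Y,B_t].
\]
Here $h_R$ and $H_R$ act on different tensor factors. For $t\ge0$, Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
\norm{[\ba_x,B_t]}\le\sum_y\norm{\one_xe^{ith_R}\one_y}\,c_y(B)
+\int_0^t\sum_y\norm{\one_xe^{i(t-r)h_R}\one_y}\,\norm{[\one_yY,B_r]}\dd r,
\end{equation}
and the same holds for $B^*$. In particular, $S(t)=\max_xe^{m|x|/2}c_x(B_t)$ is locally bounded.

By \eqref{eq:kernel} and Schur's test, conjugation with $e^{m|\cdot-y|}$ changes $h_R$ by an operator of norm at most $CK$. Hence $\norm{\one_xe^{ith_R}\one_y}\le Ce^{CK|t|-m|x-y|}$. Inserting this and \eqref{eq:source} in \eqref{eq:duhamel}, we obtain
\[
S(t)\le Ce^{CKt}S(0)+CK\int_0^te^{CK(t-r)}S(r)\dd r .
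\]
Gronwall's inequality yields \eqref{eq:lr}. Negative times are treated in the same way.
\end{proof}

\subsection{The light cone and the infinite-volume dynamics}

We need the light cone also in moving frames. Let $\mathbf e$ be one of the two coordinate vectors and let $P=\dG(\mathbf e\cdot\po)$. For $\kappa\in(2\pi/\ell)\Z$, let $\Gamma_\kappa$ be multiplication by $\prod_je^{i\kappa\mathbf e\cdot x_j}$, and put $\gamma_\kappa(X)=\Gamma_\kappa X\Gamma_\kappa^*$. Galilei invariance means that
\begin{equation}\label{eq:galilei}
\gamma_\kappa(H)=H-2\kappa P+\kappa^2N,
\end{equation}
where $H$, $P$ and $N$ commute.

\begin{prop}[Light cone on the torus]\label{prop:cone}
There are $C_1,c_0>0$ such that the following holds with $K=C_1\log R$ and $T_R=c_0R/\log R$. For $B\in\Pc$, large $R$, $\ell\ge20R$, $|t|\le T_R$ and $\kappa\in(2\pi/\ell)\Z$ with $|\kappa|\le1$,
\[
\norm{\gamma_\kappa(\tau_t(B)-B_{R,t})\Omega}\le C_B\bigl(R^{-1/2}+|\kappa|\bigr)
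+2\bigl\lVert\one\bigl(|L|\ge\tfrac{\log R}{4\beta}\bigr)B\Omega\bigr\rVert .
\]
\end{prop}

\begin{proof}
Let $\Omega_\kappa=\Gamma_\kappa^*\Omega\Gamma_\kappa$, so that $\norm{\gamma_\kappa(X)\Omega}=\norm{X\Omega_\kappa}$. By \eqref{eq:galilei}, $\Omega_\kappa$ commutes with $H$. Its state has the same position distribution as $\omega_\ell$, and its momenta are shifted by at most $1$. So Lemmas~\ref{lem:number} and~\ref{lem:momentum} hold for it as well.

\emph{Step 1: An intermediate Hamiltonian.} We truncate $H$ only inside $\Lambda_{3R}$. Let $\chi=\chi_0(\cdot/R)$, where $\chi_0\in C_c^\infty((-3,3)^2;[0,1])$ equals $1$ on $[-2,2]^2$. The operator
\[
\po^2-\chi\po^2\chi=\po\cdot(1-\chi^2)\po+\chi(\Delta\chi)
\]
on $C^\infty(\T_\ell)$ is bounded below. Its Friedrichs extension $h_{\rm out}$ vanishes on $L^2(\Lambda_R)$. Set $H'=H_R+H_\partial+H_{\rm out}$, where
\begin{align*}
H_\partial&=\sum_{(x,y)\in\Lambda_{3R}^2\setminus\Lambda_R^2}\bigl(\bb_x^*\,\chi\epsilon(\po)\chi\,\bb_y+\tfrac12U_{xy}\bigr),\\
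H_{\rm out}&=\dG\bigl(h_{\rm out}-\mu\one_{\Lambda_R^c}-\tfrac12W(0)\one_{\Lambda_{3R}\setminus\Lambda_R}\bigr)+{\sum_{i<j}}'\,W_\ell(x_i-x_j).
\end{align*}
The primed sum runs over the pairs which have no particle in $\Lambda_R$ and are not contained in $\Lambda_{3R}$. In each sector, $H'$ is a bounded perturbation of $\dG(h_{\rm out})$. It is thus self-adjoint, and its domain contains the smooth functions of each sector.

The term $H_{\rm out}$ acts only on the Fock space over $L^2(\Lambda_R^c)$, and $H_\partial$ is bounded. We expand $B$ into monomials and use Duhamel's formula, \eqref{eq:kernel} and Lemma~\ref{lem:lr}. Every pair $(x,y)$ in $H_\partial$ has $|x-y|+\min\{|x|,|y|\}\ge R$, so
\begin{equation}\label{eq:step1}
\norm{e^{itH'}Be^{-itH'}-B_{R,t}}\le|t|\sup_{|r|\le|t|}\norm{[H_\partial,B_{R,r}]}
\le C_B|t|R^4K^3e^{CK|t|-mR/2}.
\end{equation}

\emph{Step 2: The truncation error.} We claim that, if $C_1$ is large enough,
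\begin{equation}\label{eq:step2}
\norm{(H-H')\Omega_\kappa}\le CR^{-2}.
\end{equation}
The difference $H-H'$ is the sum of three terms. The first is
\[
\dG\bigl(\chi(\po^2-\epsilon(\po))\chi\bigr)=(2\pi)^{-2}\int\bigl(|q|^2-\epsilon(q)\bigr)a^*(\chi e_q)a(\chi e_q)\dd q .
\]
Here $\norm{a^*(\chi e_q)}\le CR$. By \eqref{eq:occ} and Lemma~\ref{lem:momentum},
\[
\norm{a(\chi e_q)\Omega_\kappa}\le C\sup_pe^{-c|p|}|\hat\chi(p-q)|\le CR^2\bigl(e^{-c|q|/2}+\ip{Rq}^{-6}\bigr).
\]
By \eqref{eq:eps}, the first term contributes at most $CR^3(e^{-cK}+R^{-6})$.

The second term consists of the pairs with one particle in $\Lambda_R$ and the other outside $\Lambda_{3R}$, and of $W_\ell-W$ for the pairs inside $\Lambda_{3R}$. Since $\norm{N_xN_y\Omega_\kappa}\le C$, it contributes at most $CR^4e^{-mR}$.

The third term, which we call $Y'$, is the change of $H_R+H_\partial$ when $\theta$ is replaced by $1$. It vanishes on the range of the projection $G$ onto the configurations with $N_x\le K$ for all cells in $\Lambda_{3R}$. It also satisfies $\norm{Y'\psi}\le CR^4K^2\norm{N_{\Lambda_{3R}}^2\psi}$. By Cauchy--Schwarz and Lemma~\ref{lem:number},
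\[
\norm{Y'\Omega_\kappa}\le CR^4K^2\,\omega_\ell(N^8_{\Lambda_{3R}})^{1/4}\,\omega_\ell(1-G)^{1/4}\le CR^9K^2e^{-cK}.
\]
This proves \eqref{eq:step2}. We fix $C_1$, and then choose $c_0\le1$ so small that \eqref{eq:step1} is at most $C_B/R$ for $|t|\le T_R$.

\emph{Step 3: Comparison of $H$ and $H'$.} Let $D_t=e^{itH}-e^{itH'}$. Since $\Omega_\kappa$ commutes with $H$, Duhamel's formula and \eqref{eq:step2} give $\norm{D_t\Omega_\kappa}\le C/R$ for $|t|\le T_R$. Write
\[
\tau_t(B)-e^{itH'}Be^{-itH'}=D_tBe^{-itH}+e^{itH'}BD_{-t}.
\]
Applied to $\Omega_\kappa$, the second term has norm at most $C_B/R$. The first has norm
\[
\norm{D_tB\Omega_\kappa}=\norm{\gamma_\kappa(D_t)\gamma_\kappa(B)\Omega}\le\norm{\gamma_\kappa(D_t)B\Omega}+C_B|\kappa|,
\]
because $\norm{\gamma_\kappa(B)-B}\le C_B|\kappa|$. It remains to apply \eqref{eq:transfer} with $D=\gamma_\kappa(D_t)$ and $E=(\log R)/(4\beta)$.
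\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Let $P_k$ be finite-rank projections increasing to $\one_{\Lambda_R}$. By Lemma~\ref{lem:momentum} and Dini's theorem,
\[
\omega_\ell\bigl(\dG(\one_{\Lambda_R}-P_k)\bigr)\le C\sup_pe^{-c|p|}\norm{(\one_{\Lambda_R}-P_k)e_p}^2\longrightarrow0
\]
uniformly in $\ell$. Also $\omega_\ell(N_{\Lambda_R})\le CR^2$. So the density matrices of $\omega_\ell$ on $\Bf_R$ are concentrated on a finite-dimensional subspace, up to a uniformly small error. They are therefore precompact in trace norm, and they converge along the chosen sequence. Hence $\omega$ is locally normal, $\pi_\omega$ extends normally to each $\Bf_R$, and $\omega_\ell\to\omega$ on $\Bf_R$.

For $B\in\Pc$, the last term in \eqref{eq:transfer} is at most $C_B\norm D/E$. In this form the inequality passes to the limit for $D\in\Bf_R$, and then to all $D\in\M$ by Kaplansky's theorem. It follows that $\Omega_\omega$ is separating. It also follows that a bounded sequence $D_k\in\M$ converges strongly whenever $D_k\Omega_\omega$ converges.

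For $\kappa=0$, the bound in Proposition~\ref{prop:cone} is at most $C_B/\log R$. So $B_{R,t}\Omega_\omega$ is a Cauchy sequence in $R$, and we define $\tau_t^\omega(B)\in\M$ as the strong limit of $B_{R,t}$. To prove \eqref{eq:green}, replace the factors $\tau_{t_j}(B_j)$ by $(B_j)_{R,t_j}$ one at a time, from left to right. Each error is bounded by a constant times
\[
\norm{D\,\tau_{t_{j+1}}(B_{j+1})\cdots\tau_{t_k}(B_k)\Omega},\qquad D=\tau_{t_j}(B_j)-(B_j)_{R,t_j}.
\]
We have $\norm{L\tau_t(B)\Omega}\le C_B$. Repeated use of \eqref{eq:transfer} therefore shows that this error tends to zero as $R\to\infty$, uniformly in $\ell\ge20R$. Taking $\ell\to\infty$ and then $R\to\infty$ proves \eqref{eq:green}.

By \eqref{eq:green}, the formula $U_tB\Omega_\omega=\tau^\omega_t(B)\Omega_\omega$ defines isometries with $U_t^*=U_{-t}$, $U_{-r}^*U_t=U_{r+t}$ and $U_t^*\tau^\omega_t(B)U_t=B$. Lemma~\ref{lem:transfer} gives $\norm{(U_t-1)B\Omega_\omega}\le C_B|t|$. Thus $U_t=e^{itL_\omega}$ is a strongly continuous unitary group, and it implements automorphisms of $\M$. The KMS condition is equivalent to
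\[
\int f(t)\,\omega(A\tau^\omega_t(B))\dd t=\int f(t+i\beta)\,\omega(\tau_t^\omega(B)A)\dd t
\]
for all $f$ with $\hat f\in C_c^\infty(\R)$, see \cite[Proposition~5.3.12]{BR}. For $A,B\in\Pc$ this follows from the finite-volume identity by dominated convergence. It extends to $\M$ by Kaplansky's theorem.

Finally, by \eqref{eq:green} the spectral measures of $L$ in $B\Omega$ converge weakly to that of $L_\omega$ in $B\Omega_\omega$. The limit has a finite second moment by Lemma~\ref{lem:transfer}. Therefore
\begin{equation}\label{eq:tail}
\limsup_{\ell\to\infty}\norm{\one(|L|\ge E)B\Omega}\le\norm{\one(|L_\omega|\ge E)B\Omega_\omega}=o(1/E),\qquad E\to\infty .
\end{equation}
Together with Proposition~\ref{prop:cone}, this gives \eqref{eq:cone}.
\end{proof}

\subsection{Local boosts}

For a real $g\in C^\infty(\T_\ell)$ let $V=e^{in(g)}$. This unitary adds the momentum $\nabla g(x)$ to a particle at $x$. On Hilbert--Schmidt operators it induces the unitary $\V\xi=V\xi V^*$.

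\begin{lem}[Cost of a local boost]\label{lem:boost}
If $\norm{\nabla g}_\infty\le1$, then
\[
\norm{\V\Omega-\Omega}\le C\norm{\nabla g}_2,\qquad
\norm{L\V\Omega}\le C\bigl(\norm{\nabla^2g}_2+\norm{\nabla^3g}_2\bigr).
\]
\end{lem}

\begin{proof}
For $r,r'>0$ one has $(\sqrt r-\sqrt{r'})^2\le\frac14(r-r')(\log r-\log r')$. In an eigenbasis of $H$ this gives
\begin{equation}\label{eq:skew}
\norm{[Z,\Omega]}^2\le\frac\beta4\,\omega_\ell([Z,[H,Z]])
\end{equation}
whenever $Z$ is the second quantization of a symmetric differential operator of order at most one with smooth coefficients. For $Z=n(f)$ the double commutator is $2n(|\nabla f|^2)$. Hence
\begin{equation}\label{eq:fsum}
\norm{[n(f),\Omega]}\le C\norm{\nabla f}_2 .
\end{equation}
The first claim follows, because $\norm{\V\Omega-\Omega}\le\norm{[n(g),\Omega]}$.

Put $v=\nabla g$, $z=\po\cdot v+v\cdot\po$ and $Z=\dG(z)$. Then $V^*HV=H+Z+n(|v|^2)$, so
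\[
\norm{L\V\Omega}\le\norm{[Z,\Omega]}+\norm{[n(|v|^2),\Omega]}.
\]
The last term is at most $C\norm{\nabla v}_2$ by \eqref{eq:fsum}. For the other term we use \eqref{eq:skew}.

The kinetic part of the double commutator is $\dG([z,[\po^2,z]])$, and $[z,[\po^2,z]]=\sum_{|\alpha|\le2}u_\alpha\partial^\alpha$. Each $u_\alpha$ is a linear combination of products of two components of $v$, which carry $4-|\alpha|$ derivatives in total. By translation invariance, the expectation equals
\[
\sum_{|\alpha|\le2}\Bigl(\ell^{-2}\sum_p\varrho(p)(ip)^\alpha\Bigr)\int u_\alpha(x)\dd x .
\]
We integrate by parts until each factor $v$ carries one or two derivatives. By Lemma~\ref{lem:momentum}, the sum is at most $C(\norm{\nabla v}_2^2+\norm{\nabla^2v}_2^2)$.

With $\tilde v=(v\cdot\nabla)v$, the potential part of the double commutator is $4\sum_{i<j}I(x_i,x_j)$, where
\[
I(x,y)=(v(x)-v(y))\cdot\nabla^2W_\ell(x-y)(v(x)-v(y))+(\tilde v(x)-\tilde v(y))\cdot\nabla W_\ell(x-y).
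\]
The pair density of $\omega_\ell$ is a function $\varrho_2$ of $r=x-y$. By Lemma~\ref{lem:number}, its integral over any cell is at most $C$. At fixed $r$, the term with $\tilde v$ integrates to zero. By \eqref{eq:W}, the other term contributes at most
\[
C\norm{\nabla v}_2^2\int|r|^2e^{-m|r|}\varrho_2(r)\dd r\le C\norm{\nabla v}_2^2 .\qedhere
\]
\end{proof}

\subsection{Proof of the ergodicity theorem}\label{sec:main}

Let $\alpha_r$ be the translation by $r\mathbf e$. On the torus, $\alpha_r(B)=e^{-irP}Be^{irP}$. For $B\in\Pc$ the map $r\mapsto\alpha_r(B)$ is smooth in norm, and its derivative $\partial B$ at $0$ belongs to $\Pc$. Let $\Pi$ be the orthogonal projection onto $\ker L_\omega$.

\begin{prop}[Virial identity]\label{prop:virial}
For every $B\in\Pc$ one has $\Pi\,\partial B\,\Omega_\omega=0$. Consequently, every vector in $\ker L_\omega$ is translation invariant.
\end{prop}

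\begin{proof}
Fix $A,B\in\Pc$ and $0<\eta<1$. We show that $\ip{A\Omega_\omega,\Pi\,\partial B\,\Omega_\omega}=O(\eta)$. All estimates below hold for $R$ large depending on $\eta$, and then for $\ell$ large depending on $R$ and $\eta$. The constants in $O(\cdot)$ may depend on $A$ and $B$, but not on $\eta$, $R$ or $\ell$.

\emph{Step 1: Choice of the boost.} There is a real $g_0\in C_c^\infty(\R^2)$ with
\[
g_0(x)=\mathbf e\cdot x\ \text{ on }[-1,1]^2,\qquad\norm{\nabla^2g_0}_2\le\eta .
\]
Indeed, take $g_0(x)=(\mathbf e\cdot x)\,u(S^{-1}\log|x|)$ with $S\ge1$, where $u$ is smooth, $u=1$ on $(-\infty,1]$ and $u=0$ on $[2,\infty)$. Then $\nabla^2g_0$ is supported in $\{e^S\le|x|\le e^{2S}\}$ and bounded by $C/(S|x|)$, so $\norm{\nabla^2g_0}_2^2\le C/S$.

Let $\kappa_0=\eta/\norm{\nabla g_0}_2$, and let $\kappa$ be a point of $(2\pi/\ell)\Z$ nearest to $\kappa_0/R$. We use the boost $g=\kappa Rg_0(\cdot/R)$. Since the dimension is two,
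\[
\norm{\nabla g}_2=\kappa R\norm{\nabla g_0}_2,\qquad
\norm{\nabla^2g}_2=\kappa\norm{\nabla^2g_0}_2,\qquad
\norm{\nabla^3g}_2=\kappa R^{-1}\norm{\nabla^3g_0}_2 .
\]
Put $\V_t=e^{-itL}\V e^{itL}$. By Lemma~\ref{lem:boost},
\begin{equation}\label{eq:cost}
\norm{\V_t\Omega-\Omega}=O(\eta),\qquad\norm{\V_t\Omega-\V_{t'}\Omega}=O(\eta\kappa|t-t'|).
\end{equation}
We use three times and one length,
\[
t_1=\frac R{(\log R)^2},\qquad t_0=\frac{T_R}2,\qquad t_2=R\log R,\qquad\lambda=2\kappa t_0 .
\]
As $\ell\to\infty$, the length $\lambda$ tends to $c_0\kappa_0/\log R$. In particular, every error which is $o(1/\log R)$ at fixed $\eta$ is $O(\eta\lambda)$.

Call $\xi$ a \emph{test vector} if $\xi=\Omega Y$ with $\norm Y=O(1)$. Test vectors satisfy $\norm{D\xi}=O(\norm{D\Omega})$ for bounded $D$, and $e^{itL}$ maps them to test vectors. Let
\[
M_k=e^{-t_k^2L^2/2},\qquad k=1,2 .
\]
This is the average of $e^{itL}$ over a centered Gaussian time of variance $t_k^2$. The vectors $M_kA\Omega$ and $M_kB\Omega$ are test vectors by \eqref{eq:right}, where the kernel has $L^1$-norm $e^{\beta^2/(8t_k^2)}\le2$.

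\emph{Step 2: Inside the light cone the boost acts as a translation.} We claim that for test vectors $\xi$ and $|t|\le T_R$,
\begin{equation}\label{eq:doppler}
\ip{\xi,\V_tB\Omega}=\ip{\xi,\alpha_{2\kappa t}(B)\V_t\Omega}+O(\eta\lambda).
\end{equation}
Let $D=\tau_t(B)-B_{R,t}$. By Proposition~\ref{prop:cone} and \eqref{eq:tail}, applied to $B$ and to $B^*$, both $\norm{D\Omega}$ and $\norm{\gamma_\kappa(D)^*\Omega}$ are $O(\eta\lambda)$. Since $g(x)=\kappa\,\mathbf e\cdot x$ on $\Lambda_R$, we have $VB_{R,t}V^*=\gamma_\kappa(B_{R,t})$. With $\xi'=e^{itL}\xi$, it follows that
\begin{align*}
\ip{\xi,\V_tB\Omega}=\ip{\xi',\V\tau_t(B)\Omega}
&=\ip{\xi',\gamma_\kappa(B_{R,t})\V\Omega}+O(\eta\lambda)\\
&=\ip{\xi',\gamma_\kappa(\tau_t(B))\V\Omega}+O(\eta\lambda).
\end{align*}
By \eqref{eq:galilei},
\[
\gamma_\kappa(\tau_t(B))=\tau_t\alpha_{2\kappa t}\bigl(e^{it\kappa^2N}\gamma_\kappa(B)e^{-it\kappa^2N}\bigr).
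\]
In norm this differs from $\tau_t\alpha_{2\kappa t}(B)$ by $O(\kappa+\kappa^2|t|)=O(\eta\lambda)$. This proves \eqref{eq:doppler}.

\emph{Step 3: A bounded substitute for the momentum.} Let $\Theta=\V_{t_0}-\V$, so that $\norm\Theta\le2$ and $e^{-itL}\Theta e^{itL}=\V_{t+t_0}-\V_t$. For $|t|\le t_0$, \eqref{eq:doppler} gives
\begin{align*}
\ip{\xi,e^{-itL}\Theta e^{itL}B\Omega}
&=\ip{\xi,(\alpha_{2\kappa t+\lambda}(B)-\alpha_{2\kappa t}(B))\V_{t+t_0}\Omega}\\
&\quad+\ip{\xi,\alpha_{2\kappa t}(B)(\V_{t+t_0}-\V_t)\Omega}+O(\eta\lambda)\\
&=\lambda\ip{\xi,\partial B\,\Omega}+O(\eta\lambda).
\end{align*}
In the last line we used \eqref{eq:cost} and $\alpha_{2\kappa t+\lambda}(B)-\alpha_{2\kappa t}(B)=\lambda\,\partial B+O(\lambda^2)$.

Replace $\xi$ by $e^{-itL}\xi$ and average over a Gaussian time of variance $t_1^2$. The times $|t|>t_0$ have probability at most $t_1^2/t_0^2=O((\log R)^{-2})$. We obtain the first of the two relations
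\begin{equation}\label{eq:theta}
\begin{aligned}
\ip{\xi,\Theta M_1B\Omega}&=\lambda\ip{\xi,M_1\partial B\,\Omega}+O(\eta\lambda),\\
\ip{\xi,\Theta^*M_1A\Omega}&=-\lambda\ip{\xi,M_1\partial A\,\Omega}+O(\eta\lambda).
\end{aligned}
\end{equation}
The second follows in the same way, since replacing $\kappa$ by $-\kappa$ turns $\V$ into $\V^*$ and $\Theta$ into $\Theta^*$.

\emph{Step 4: The error from outside the cone is quadratic.} We have $\norm{(e^{it_0L}-1)M_2}\le t_0/t_2$, and $\V$ is unitary. By the definition of $\Theta$,
\[
\ip{M_2A\Omega,\Theta M_2B\Omega}=O(t_0/t_2)=O(\eta\lambda).
\]
On the other hand, put $\zeta_A=(M_2-M_1)A\Omega$ and $\zeta_B=(M_2-M_1)B\Omega$. Then
\[
\ip{M_2A\Omega,\Theta M_2B\Omega}
=\ip{M_2A\Omega,\Theta M_1B\Omega}+\ip{\Theta^*M_1A\Omega,\zeta_B}+\ip{\zeta_A,\Theta\zeta_B}.
\]
Both $M_2A\Omega$ and $\zeta_B$ are test vectors, so \eqref{eq:theta} applies to the first two terms. Dividing by $\lambda$, we find
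\begin{equation}\label{eq:key}
|\ip{M_2A\Omega,M_1\partial B\,\Omega}|\le O(\eta)+\norm{\partial A}\norm{\zeta_B}+\frac2\lambda\norm{\zeta_A}\norm{\zeta_B}.
\end{equation}
This inequality involves only time averages of two-point functions. By \eqref{eq:green} we may let $\ell\to\infty$. Thus \eqref{eq:key} holds for all large $R$ with $\Omega_\omega$ and $L_\omega$ in place of $\Omega$ and $L$, and with $\lambda=c_0\kappa_0/\log R$. From now on $M_k$, $\zeta_A$ and $\zeta_B$ refer to infinite volume.

\emph{Step 5: Choice of the scale.} Let $R_j=(j!)^4$. For $j\ge j_0$ we have $(j+1)^4\ge(\log R_{j+1})^3$, and hence
\[
t_1(R_j)\le t_2(R_j)\le t_1(R_{j+1}).
\]
For each $E\in\R$, the numbers $e^{-t_1(R_j)^2E^2/2}-e^{-t_2(R_j)^2E^2/2}$ with $j\geq j_0$ are therefore nonnegative, and their sum is at most $1$. The spectral theorem and Cauchy--Schwarz give
\[
\sum_{j\ge j_0}\norm{\zeta_A(R_j)}\,\norm{\zeta_B(R_j)}\le\norm A\norm B .
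\]
But $\log R_j\le4j\log j$, so $\sum_j1/\log R_j=\infty$. Hence $\norm{\zeta_A}\norm{\zeta_B}\log R\to0$ along a subsequence of $(R_j)$. As $R\to\infty$, both $M_1$ and $M_2$ converge strongly to $\Pi$, and so $\zeta_B\to0$. Along the subsequence, \eqref{eq:key} yields $\ip{A\Omega_\omega,\Pi\,\partial B\,\Omega_\omega}=O(\eta)$.

Since $\eta$ and $A$ were arbitrary, $\Pi\,\partial B\,\Omega_\omega=0$. Applying this to $\alpha_r(B)$ shows that $\Pi\alpha_r(B)\Omega_\omega$ does not depend on $r$. So the unitaries $S_r$ defined by $S_rB\Omega_\omega=\alpha_r(B)\Omega_\omega$ satisfy $\Pi S_r=\Pi$. Taking adjoints gives $S_r\Pi=\Pi$ for all $r$. This holds for both coordinate vectors $\mathbf e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q\in\M$ be conserved. By Proposition~\ref{prop:virial}, $Q\Omega_\omega$ is translation invariant. Given $\varepsilon>0$, Kaplansky's theorem provides $B\in\Pc$ with $\norm B\le\norm Q$ and $\norm{(Q-B)\Omega_\omega}\le\varepsilon$. Take $r$ larger than the diameter of the support of $B$, and set
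\[
B_n=\frac1n\sum_{k=1}^n\alpha_{kr}(B).
\]
Then $\norm{(Q-B_n)\Omega_\omega}\le\varepsilon$ for all $n$.

The even part of $B_n$ commutes with any fixed element of $\Pc$ up to $O(1/n)$. The odd part $O_n$ satisfies $\norm{O_n^*O_n+O_nO_n^*}\le2\norm B^2/n$, because odd elements with disjoint supports anticommute. So every weak limit point $Z_\varepsilon$ of $(B_n)$ is central. It satisfies $\norm{Z_\varepsilon}\le\norm Q$ and $\norm{(Q-Z_\varepsilon)\Omega_\omega}\le\varepsilon$. Since $\Omega_\omega$ is separating, $Z_\varepsilon\to Q$ strongly, and $Q$ is central.

Conversely, let $Z$ be central and $A\in\M$. By the KMS condition, $t\mapsto\omega(A\tau_t^\omega(Z))$ extends to a bounded entire function with period $i\beta$. It is therefore constant, and $Z$ is conserved.

Now let $E\in\R$ and $A\in\M$. By the mean ergodic theorem,
\begin{equation}\label{eq:mean}
\one_{\{E\}}(L_\omega)A\Omega_\omega=X\Omega_\omega,
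\end{equation}
where $X\in\M$ is a weak limit point of $T^{-1}\int_0^Te^{-iEt}\tau^\omega_t(A)\dd t$. It satisfies $\tau_t^\omega(X)=e^{iEt}X$. The elements $X^*X$ and $XX^*$ are conserved, hence central. Therefore
\[
(X^*X)^2=(X^*X)(XX^*)=(XX^*)^2,
\]
which implies $X^*X=XX^*$. The KMS condition gives $\omega(XX^*)=e^{-\beta E}\omega(X^*X)$, so $X=0$ unless $E=0$. Thus $0$ is the only eigenvalue. For $E=0$ the element $X$ is central. If $\M$ is a factor, $X$ is then a scalar, and $\ker L_\omega=\mathbb C\Omega_\omega$.
\end{proof}

\subsection{Return to equilibrium}

\begin{proof}[Proof of Corollary~\ref{cor:rte}]
Let $A\in\M$, and let $Z$ be the central element with $\Pi A\Omega_\omega=Z\Omega_\omega$ given by \eqref{eq:mean}. Then $\omega(Z)=\omega(A)$. By Theorem~\ref{thm:main}, the vector $(A-Z)\Omega_\omega$ lies in the continuous spectral subspace of $L_\omega$. Wiener's theorem gives
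\[
\lim_{T\to\infty}\frac1T\int_0^T\bigl|\varphi(\tau^\omega_t(A))-\varphi(Z)\bigr|\dd t=0
\]
for every functional of the form $\varphi=\ip{\xi,\,\cdot\;\Omega_\omega}$ with $\xi\in\mathcal H_\omega$. Since $\Omega_\omega$ is separating, these functionals are norm dense in the predual of $\M$. The limit therefore holds for every normal state $\varphi$.

If $\varphi$ agrees with $\omega$ on the center, then $\varphi(Z)=\omega(A)$. This is the case for $\varphi=\omega(u^*\cdot u)$ with $u\in\M$ unitary, and it is the case for every normal state if $\M$ is a factor.
\end{proof}

\end{document}
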